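# Strong Cosmic Censorship in spherical symmetry for Hölder and Sobolev metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Luk and Oh proved that generic two-ended spherically symmetric solutions of the Einstein–Maxwell-scalar-field equations have no $C^2$ future extension, although they extend continuously. We prove that these spacetimes have no future extension with a Hölder continuous metric of any exponent, and none with a continuous metric in $W^{s,p}_{loc}$ for $sp>1$. The data may be large, and the extension need not be symmetric or satisfy any equation. This establishes the $H^1$ formulation of Strong Cosmic Censorship for this model, and the result is sharp on the scale $W^{1,p}$. The method also gives a criterion for the Hölder inextendibility of weak null singularities without symmetry.

## 1. Introduction

> *The $W^{1,2}_{loc}$ formulation of the strong cosmic censorship conjecture would follow if such blow up statements may be generalized to arbitrary nontrivial $C^0$ extensions.*
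> — Luk and Oh [LO1]

### 1.1 Determinism and the regularity of extensions

Penrose's Strong Cosmic Censorship conjecture asks that the maximal globally hyperbolic development of generic initial data be inextendible. Its truth depends on the regularity demanded of an extension. Charged and rotating black holes extend continuously across their Cauchy horizons [D1, DR, DL]. Excluding $C^2$ extensions, on the other hand, leaves open a continuation as a weak solution. Christodoulou [C] therefore proposed to exclude continuous metrics with locally square-integrable Christoffel symbols, that is, the class $C^0\cap W^{1,2}_{loc}$. This is the *$H^1$ formulation*. We refer to Van de Moortel's review [VdM] for its history.

We use the standard notion of future extension [GL, S2].

**Definition 1.1.** An *extension* of a smooth spacetime $(M,g)$ is a smooth isometric embedding onto a proper open subset of a connected manifold $\tilde M$ with a continuous Lorentzian metric $\tilde g$. The *future boundary* $\partial^+M$ consists of the endpoints $\zeta(0)\notin M$ of smooth timelike curves $\zeta:[-1,0]\to\tilde M$ whose restriction to $[-1,0)$ is future-directed in $M$. A *future extension* is one with $\partial^+M\neq\emptyset$.

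### 1.2 The Einstein–Maxwell-scalar-field model and previous results

We consider the system
$$Ric-\tfrac12\,Scal\cdot g=2(\mathbb T^{SF}+\mathbb T^{EM}),\qquad \Box_g\phi=0,\qquad dF=0,\qquad \nabla^\mu F_{\mu\nu}=0,\tag{1.1}$$
with the usual stress-energy tensors of a real massless scalar field $\phi$ and a Maxwell field $F$. Since $Ric=2\,d\phi\otimes d\phi+2\,\mathbb T^{EM}$, solutions obey the strong energy condition
$$Ric(T,T)\ge0\quad\text{for all timelike }T.\tag{1.2}$$

The *admissible data* of Luk–Oh [LO1] are spherically symmetric, two-ended and asymptotically flat. They have non-zero charge and satisfy a condition that excludes anti-trapped spheres. No smallness is imposed. The *generic set* $\mathcal G$ consists of the admissible data whose two late-time tail coefficients $\mathfrak L_{(\omega_0)\infty}$ and $\mathfrak L'_{(\omega_0)\infty}$ are non-zero.

**Theorem 1.2 ([LO1, LO2]).** *The set $\mathcal G$ is open in a weighted $C^1$ topology and dense in a weighted $C^\infty$ topology. The development of data in $\mathcal G$ has no $C^2$ future extension.*

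The review [VdM, §4.6] presents this as the definitive statement known for the model and lists the $H^1$ version as open. The closest results below $C^2$ are the following.

- Sbierski [S3] excluded locally Lipschitz extensions for small generic perturbations of Reissner–Nordström.
- Cameron–Sbierski [CS] excluded $C^0\cap W^{1,p}_{loc}$ extensions, $p>1$, across the Cauchy horizon of such perturbations. They assume that the extension is itself spherically symmetric, with the same orbits.
- In vacuum, Sbierski [S4] gave a criterion for the Lipschitz inextendibility of weak null singularities. Luk–Sbierski [LS] verified it inside rotating black holes. See [CS, §1] for the independent work of Gurriaran.
- The preprint [O] shows that, near a fixed Kerr solution, the vacuum data with a $C^0\cap W^{1,2}_{loc}$ future extension form a meagre set. It concerns different equations, and it neither implies nor follows from our results.

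These works leave two questions open.

**Problem 1.3.** Does the $H^1$ formulation hold on $\mathcal G$, with arbitrary extensions allowed? How much regularity beyond continuity can an extension have?

### 1.3 Main results

**Theorem 1.4.** *Let $(M,g)$ be the maximal globally hyperbolic future development of smooth data in $\mathcal G$. Then $(M,g)$ has no future extension whose metric lies in one of the following classes:*

1. *$C^0\cap W^{s,p}_{loc}$, where $0<s\le1$, $1<p<\infty$ and $sp>1$;*
2. *$C^{0,\beta}_{loc}$, where $\beta>0$;*
3. *metrics with local modulus of continuity $O(|\log\ell|^{-N})$, where $N>2\alpha+2$ and $\alpha$ is the exponent in the Luk–Oh lower bound (5.4).*

The case $(s,p)=(1,2)$ is the $H^1$ formulation. Dafermos's extension is continuous with locally integrable Christoffel symbols ([D1]; see [CS, §1]). Hence **a $C^0\cap W^{1,p}_{loc}$ future extension exists if and only if $p=1$.**

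Our second result uses no symmetry. Let $M=(-1,1)_u\times(-1,0)_v\times\mathbb S^2$ carry a smooth metric
$$g=-\Omega^2du\,dv+\gamma_{AB}(d\theta^A-b^Adv)(d\theta^B-b^Bdv),\tag{1.3}$$
with $u$ and $v$ increasing to the future. We assume:

- $\Omega,\gamma,b$ extend continuously to $\{v=0\}$, with $\Omega>0$ and $\gamma$ positive definite;
- their first derivatives in $u$ and $\theta$ are locally bounded up to $\{v=0\}$;
- the null energy condition holds.

Put $L=\partial_v+b^A\partial_A$, and let $\hat\chi$ be its shear.

**Theorem 1.5.** *Let $P=(u_*,0,\theta_*)$ with $|u_*|<1$. Suppose that, for some $\alpha\ge0$,*
$$\int^0|v|\,\big|\log|v|\big|^\alpha\,\big(|\hat\chi|^2+Ric(L,L)\big)\,dv=\infty\tag{1.4}$$
*along the integral curve of $L$ ending at $P$. Then no extension with a locally Hölder continuous metric contains a curve $\zeta$ as in Definition 1.1 whose coordinates $(u,v,\theta)$ converge to $P$.*

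Condition (1.4) holds, for example, if $|\hat\chi|\gtrsim|v|^{-1}|\log|v||^{-n}$ for some $n$. This is the model rate for the weak null singularities of [L].

### 1.4 Conservation laws in place of curvature blow-up

In these regularity classes there is no uniform control of parallel transport. We use instead the conservation of $g(K,\dot\sigma)$, where $K$ is a Killing field and $\sigma$ a geodesic. This quantity involves no derivative of the metric.

Near a typical boundary point, maximizing geodesics are almost straight on average. Conservation along the edges of a simplex then forces $K$ to be almost a Minkowski Killing field at the vertices. Chaining simplices towards the boundary shows that $g(K,K)$ converges at a definite rate. For rotations this quantity measures the area-radius, which converges too slowly at a generic Cauchy horizon.

Several ingredients have precedents.

- Dafermos–Rendall [DRe] extended Killing fields to the boundary of $C^2$ extensions. The paper [G] combines this with a volume estimate, also at $C^2$ regularity.
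- The regularity of isometries of Hölder Riemannian metrics goes back to Calabi–Hartman [CH].
- Our averaging over geodesics is a Lorentzian form of the Cheeger–Colding segment inequality [CC].
- Confining curves to a boundary chart by timelike homotopies is due to Sbierski [S1].

Sections 2 and 3 develop the general tools. Section 4 proves Theorem 1.5, and Section 5 proves Theorem 1.4.

## 2. The boundary of a continuous extension

In Sections 2 and 3, $(M,g)$ is any smooth globally hyperbolic four-dimensional spacetime with a future extension. We write $m$ for the Minkowski metric and $\ell_k=2^{-k}$.

### 2.1 Boundary charts

**Proposition 2.1 ([S2, Proposition 2.2]; see also [GL]).** *Let $\zeta$ be as in Definition 1.1 and let $\delta>0$. There are a chart $(t,y)\in(-\varepsilon_0,\varepsilon_0)\times(-\varepsilon_1,\varepsilon_1)^3$ centred at $\zeta(0)$, in which $|\tilde g-m|<\delta$, and a Lipschitz function $f$ with values in $(-\varepsilon_0,\varepsilon_0)$, such that $D=\{t<f(y)\}\subset M$. The graph of $f$ lies in $\partial^+M$ and is achronal in the chart.*

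The chart is constructed around $\zeta$, whose final part is the negative $t$-axis. In particular $\partial_t$ is future-directed in $D$. We fix such a chart with $\delta$ small and write $q(y)=(f(y),y)$.

### 2.2 Regular boundary points

Given $q=q(y)$, make an affine change of coordinates that sends $q$ to the origin, preserves the vertical direction, and makes $\tilde g(q)=m$. When we work near $q$, components and Euclidean norms refer to these coordinates. Set
$$W=\big\{-2+0.99|y|<t<-\tfrac1{32}-0.99|y|\big\}.$$
The closure of $W$ lies in the open past cone of $m$. For large $k$, the segments from $\ell_kW$ to $q$ are therefore timelike, and achronality gives $\ell_kW\subset D$. Define
$$\eta_k=\frac1{|\ell_kW|}\int_{\ell_kW}|g-m|,\qquad \bar\eta_k=\sup_{\ell_kW}|g-m|.$$

**Definition 2.2.** Let $\nu>0$. The point $q$ is *$\nu$-regular* if either

- $\sum_k k^\nu\bar\eta_k^{1/2}<\infty$, or
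- $M$ satisfies (1.2) and $\sum_k k^\nu\eta_k^{1/2}<\infty$.

**Lemma 2.3.** *(i) If $\tilde g$ has modulus of continuity $O(|\log\ell|^{-N})$ with $N>2\nu+2$, then every $q(y)$ is $\nu$-regular. For a Hölder metric this holds for all $\nu$.*

*(ii) If $M$ satisfies (1.2) and $\tilde g$ lies in class 1 of Theorem 1.4, then for almost every $y$ the point $q(y)$ is $\nu$-regular for all $\nu$.*

*Proof.* Part (i) follows from $\bar\eta_k=O(k^{-N})$.

For (ii), work in a relatively compact part of the boundary chart. Define a finite measure $\mathfrak m$ by
$$d\mathfrak m=|\partial\tilde g|^p\,dx\quad(s=1),\qquad d\mathfrak m=\Big(\int\frac{|\tilde g(x)-\tilde g(x')|^p}{|x-x'|^{4+sp}}\,dx'\Big)dx\quad(s<1).$$
Let $\omega(y,\ell)$ be the mean oscillation of $\tilde g$ on the ball $B(q(y),\ell)$. The Poincaré inequality gives $\omega^p\le C\ell^{sp-4}\,\mathfrak m(B(q(y),\ell))$. A given point lies in this ball only for a set of $y$ of measure $O(\ell^3)$. By Fubini's theorem,
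$$\int\omega(y,\ell)^p\,dy\le C\ell^{sp-1}.$$
Fix $0<\beta<s-1/p$. Then $\sum_k\ell_k^{-\beta p}\omega(y,\ell_k)^p<\infty$ for almost every $y$. For such $y$, the averages of $\tilde g$ over consecutive dyadic balls differ by $O(\ell_k^\beta)$. They converge to $\tilde g(q(y))$ by continuity. Hence $\eta_k=O(\ell_k^\beta)$. ∎

## 3. Geodesics and conserved quantities near a regular point

Fix a $\nu$-regular point $q$. Throughout, $k$ is large.

### 3.1 Maximizing geodesics are almost straight on average

Let $w_k\in\mathbb R^3$ run periodically through $0,e_1,e_2,e_3$, and put $\bar x_k=\ell_k(-1,w_k/100)$. Any four consecutive $\bar x_k$ are linearly independent, and $\bar x_{k+4}=\bar x_k/16$. The affine hull of five consecutive points therefore contains the origin and is all of $\mathbb R^4$.

Let $B_k$ be the ball of radius $\rho_0\ell_k$ about $\bar x_k$. Choose the absolute constant $\rho_0$ so small that, after rescaling by $\ell_k^{-1}$:

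- any points $x_i\in B_i$, $k\le i\le k+4$, span a uniformly non-degenerate simplex;
- the doubled balls $2B_k,\dots,2B_{k+4}$ lie in $W$ and are pairwise uniformly timelike separated.

**Lemma 3.1.** *Let $k\le i<j\le k+4$. For almost every $(x,z)\in B_i\times B_j$ there is a unique geodesic $\sigma:[0,1]\to\ell_kW$ from $x$ to $z$ that maximizes length in $\ell_kW$. The average over $B_i\times B_j$ of*
$$E_k(x,z)=\ell_k^{-1}\big(|\dot\sigma(0)-(z-x)|+|\dot\sigma(1)-(z-x)|\big)$$
*is at most $C\bar\eta_k^{1/2}$. Under (1.2) it is at most $C\eta_k^{1/2}$.*

*Proof.* Rescale so that $\ell_k=1$, and call the two balls $X$ and $Z$. Put $h=|g-m|$. Let $\eta$ stand for $\bar\eta_k$ or $\eta_k$, according to the case.

The cones of $g$ are narrower than those of $-dt^2+0.99^2|dy|^2$, for which $W$ is an open diamond. Hence $(W,g)$ is globally hyperbolic. Let $\tau$ be its time separation. We use the following standard facts [BEE; M, §3].

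- The function $\tau$ is locally Lipschitz on $\{\tau>0\}$.
- Off the timelike cut locus, which has measure zero, $\tau$ is smooth and the maximizer is unique.
- There $d_z\tau=-g(T,\cdot)$, where $T=\dot\sigma(1)/\tau$.

Also $\tau\le C$, since length is bounded by a multiple of elapsed coordinate time. Put
$$\tau_0=\sqrt{-m(z-x,z-x)},\qquad U=(z-x)/\tau_0.$$

*Step 1: time separations.* We claim that
$$\iint_{2X\times2Z}|\tau-\tau_0|\le C\eta.\tag{3.1}$$
Using the straight segment as a competitor gives
$$\tau\ge\tau_0-C\int_0^1h\big(x+\lambda(z-x)\big)\,d\lambda.$$
The covector $-m(U,\cdot)$ is $g$-timelike, with $g$-norm at least $1-Ch$. The reverse Cauchy–Schwarz inequality gives $-m(U,\dot\sigma)\ge(1-Ch(\sigma))\,\tau$. Integrating along $\sigma$,
$$\tau_0\ge\tau-C\int_0^1h(\sigma(\lambda))\,d\lambda.$$
These two inequalities prove (3.1) when $\eta=\bar\eta_k$.

Now assume (1.2). Fix $x$ and $\lambda\in[\frac12,1]$. Off the cut locus, the map
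$$z\mapsto\sigma(\lambda)=\exp_x(\lambda\exp_x^{-1}z)$$
is injective. By the Raychaudhuri equation and (1.2), the volume distortion of $\exp_x$ is non-increasing along timelike rays up to the cut point. So this map has Jacobian at least $\lambda^4$ with respect to the volume of $g$, which is comparable to Lebesgue measure. Therefore
$$\int_{2Z}h(\sigma(\lambda))\,dz\le C\int_Wh.$$
For $\lambda\le\frac12$, fix $z$ and integrate in $x$ instead. The same bounds hold for straight segments by a linear change of variables. This proves (3.1).

*Step 2: velocities.* View $U$ as a vector field in $z$. Let $\vartheta$ be the hyperbolic angle between $T$ and $U$ with respect to $g$. Then
$$U(\tau-\tau_0)=|U|_g\cosh\vartheta-1\ \ge\ \tfrac12(\cosh\vartheta-1)-Ch(z).$$
Multiply by a non-negative cutoff supported in $2Z$ and equal to $1$ on $Z$. Integrating by parts in $z$ and using (3.1), we get
$$\iint_{X\times Z}(\cosh\vartheta-1)\le C\eta.$$
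We have $|T-U|\le C(\sinh\vartheta+h)$ and $\sinh\vartheta\le\sqrt{2(\cosh\vartheta-1)}+\cosh\vartheta-1$. Hence $\iint|T-U|\le C\eta^{1/2}$.

Since $\dot\sigma(1)-(z-x)=\tau(T-U)+(\tau-\tau_0)U$, this bounds the second term of $E_k$. Reversing time bounds the first. ∎

### 3.2 A chain of simplices

Choose $x_k\in B_k$ independently and uniformly at random, and set
$$\epsilon_k=|g(x_k)-m|+\sum_{k\le i<j\le k+4}E_k(x_i,x_j).$$
By Lemma 3.1 and $\nu$-regularity, $\sum k^\nu\epsilon_k$ has finite expectation. We fix a choice of points for which
$$\sum_kk^\nu\epsilon_k<\infty.\tag{3.2}$$

Let $\sigma^k_{ij}$ be the maximizer in $\ell_kW$ from $x_i$ to $x_j$. Let $\Gamma$ be the concatenation of the $\sigma^k_{k,k+1}$. It is a broken timelike geodesic converging to $q$, and its $k$-th segment has length comparable to $\ell_k$. Since $\epsilon_k\to0$, its unit tangents at the points $x_k$ stay in a compact set of timelike vectors.

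**Proposition 3.2.** *Let $\xi$ be a one-form on $\bigcup_k\ell_kW$, possibly vector-valued, and let $0\le\mu\le\nu$. Suppose that along every $\sigma=\sigma^k_{ij}$,*
$$|\xi(\dot\sigma(1))-\xi(\dot\sigma(0))|\le\delta_k\,|\xi(\dot\sigma(0))|,\qquad\text{where }\sum_kk^\mu\delta_k<\infty.\tag{3.3}$$
*Then:*

1. *There is a constant covector $a$ such that $\xi(x_k)=a+o(k^{-\mu})$.*
2. *If $a=0$, then $\xi(x_k)=O(\ell_k)$.*
3. *If $\xi$ is scalar-valued, null and nowhere zero, then $a\ne0$.*

For a Killing field $K$, the form $\xi=g(K,\cdot)$ satisfies (3.3) with $\delta_k=0$.

*Proof.* Let $A_k(x)=a_k+\Lambda_k(x,\cdot)$ be the affine one-form that agrees with $\xi$ at $x_k,\dots,x_{k+4}$. Let $S_k$ be the symmetric part of the bilinear form $\Lambda_k$. Put
$$d_k=\ell_k|\Lambda_k|,\qquad \mathcal N_k=|a_k|+d_k.$$
By non-degeneracy of the simplex, $\mathcal N_k$ is comparable to $\max_{k\le i\le k+4}|\xi(x_i)|$.

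On each edge, (3.3) and the definition of $\epsilon_k$ give
$$|S_k(x_j-x_i,x_j-x_i)|=\big|(\xi(x_j)-\xi(x_i))(x_j-x_i)\big|\le C(\epsilon_k+\delta_k)\,\ell_k\,\mathcal N_k.$$
By polarization, these values determine $S_k$ on the basis $x_{k+1}-x_k,\dots,x_{k+4}-x_k$. Thus
$$\ell_k|S_k|\le C(\epsilon_k+\delta_k)\,\mathcal N_k.\tag{3.4}$$

The difference $A_{k+1}-A_k$ vanishes on the hyperplane through $x_{k+1},\dots,x_{k+4}$. Each of its components is therefore of the form $x\mapsto n(x-x_{k+1})\,c$, for covectors $n$ and $c$. The symmetric part of $n\otimes c$ has norm at least $|n||c|/\sqrt2$. Consequently
$$\Delta_k:=|a_{k+1}-a_k|+\ell_k|\Lambda_{k+1}-\Lambda_k|\le C\ell_k\big(|S_k|+|S_{k+1}|\big).$$
Insert (3.4) and $\mathcal N_{k+1}\le\mathcal N_k+\Delta_k$, and absorb the small multiple of $\Delta_k$. We obtain
$$\Delta_k\le\kappa_k\mathcal N_k,\qquad\text{with }\sum_kk^\mu\kappa_k<\infty.$$
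Hence $\mathcal N_j\le C\mathcal N_k$ for all $j\ge k$. It follows that $a_k$ has a limit $a$, and that
$$|a_k-a|\le C\mathcal N_k\sum_{j\ge k}\kappa_j,\qquad d_{k+1}\le\tfrac12d_k+\kappa_k\mathcal N_k.\tag{3.5}$$
Both $|a_k-a|$ and $d_k$ are therefore $o(k^{-\mu})$. This proves part 1.

Suppose $a=0$. Then (3.5) gives $|a_k|\le o(1)\,\mathcal N_k$, so $\mathcal N_k\le2d_k$ for large $k$. Hence $d_{k+1}\le\frac12(1+4\kappa_k)d_k$, and $\mathcal N_k=O(\ell_k)$. This proves part 2.

Still with $a=0$, pair $\xi(x_i)$ with the position vector $x_i$, for $k\le i\le k+4$:
$$|\xi(x_i)(x_i)|=|a_k(x_i)+S_k(x_i,x_i)|\le o(1)\,\ell_k\mathcal N_k.$$
If $\xi$ is null, the left side is at least $c\,\ell_k|\xi(x_i)|$, because $x_i$ is uniformly timelike. Then $\mathcal N_k=0$ for large $k$, so $\xi$ vanishes somewhere. This proves part 3. ∎

### 3.3 From the convergence of an area-radius to a bound on focusing

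**Lemma 3.3.** *Let $\varrho>0$ be continuous on $[\lambda_0,0]$ and satisfy $\varrho''=-G\varrho$ on $[\lambda_0,0)$, with $G\ge0$ continuous. Suppose that $\lambda_k\uparrow0$ and*
$$|\lambda_k|\ge c\,4^{-k},\qquad \varrho(\lambda_k)-\varrho(0)\le C\big(k^{-\nu}+|\lambda_k|\big).$$
*Then $\int^0|\lambda|\,|\log|\lambda||^\alpha\,G\,d\lambda<\infty$ for every $0\le\alpha<\nu$.*

*Proof.* If $\varrho'$ is bounded below, then $G$ is integrable and we are done. Otherwise $\varrho'\to-\infty$. Then $w=\varrho-\varrho(0)$ is decreasing near $0$, and $w(\lambda)/|\lambda|\to\infty$. We can thus absorb the term $|\lambda_k|$ and get $w(\lambda_k)\le Ck^{-\nu}$.

For $\lambda_k\le\lambda<\lambda_{k+1}$ we have $|\log|\lambda||\le Ck$. Hence $w(\lambda)\le C|\log|\lambda||^{-\nu}$. Taylor's formula gives, near $0$,
$$\int_\lambda^0|\lambda'|\,G\varrho\,d\lambda'=w(\lambda)+|\lambda|\varrho'(\lambda)\le C\big|\log|\lambda|\big|^{-\nu}.$$
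The range $2^j\le|\log|\lambda||<2^{j+1}$ therefore contributes $O(2^{j(\alpha-\nu)})$ to the integral in the statement. These contributions are summable. ∎

## 4. Weak null singularities without symmetry

We prove Theorem 1.5. The metric (1.3) has no Killing fields in general, but the momenta tangent to $\{v=0\}$ are almost conserved.

The spacetime is globally hyperbolic, since $u+v$ is a time function and causal diamonds are relatively compact. Suppose that a Hölder extension and a curve $\zeta$ exist. Fix $\nu>\alpha$. By Lemma 2.3, the point $q=\zeta(0)$ is $\nu$-regular, so Section 3 applies.

Along a causal curve put $w=\dot\theta-b\,\dot v$. Then $|w|^2\le C\dot u\dot v$, and so $|\dot\theta|\le C(\dot u+\dot v)$. Each point of $\ell_kW$ lies on a timelike curve joining two points of $\zeta$ within $O(\ell_k)$ of $q$. Hence the sets $\ell_kW$ converge to $P$ in the coordinates $(u,v,\theta)$, and we may use a single angular chart.

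**Almost conserved momenta.** Along a timelike geodesic define
$$\pi_u=g(\partial_u,\dot\sigma)=-\tfrac12\Omega^2\dot v,\qquad \pi_A=g(\partial_A,\dot\sigma)=\gamma_{AB}w^B.$$
For an index $I\in\{u,1,2\}$, the geodesic equation reads
$$2\dot\pi_I=-(\partial_I\Omega^2)\,\dot u\dot v+(\partial_I\gamma)(w,w)-2\gamma(\partial_Ib,w)\,\dot v.$$
No $v$-derivative of the metric appears, so $|\dot\pi_I|\le C|\pi_u|(\dot u+\dot v)$.

Write $\xi_I=g(\partial_I,\cdot)$. By Grönwall's inequality, both $\xi_u$ and the triple $(\xi_u,\xi_1,\xi_2)$ satisfy (3.3) with
$$\delta_k=C\big[(u+v)(x_{k+4})-(u+v)(x_k)\big].$$
This sequence is summable, so Proposition 3.2 applies with $\mu=0$. The triple converges along the $x_k$, and the limit of $\xi_u$ is a non-zero null covector.

**Comparison of the two charts.** Parametrize $\Gamma$ by proper time. At the points $x_k$ we now have $|\pi_u|\approx1$ and $|\pi_A|\le C$. Grönwall's inequality extends these bounds to each segment. Thus $\dot v\approx1$ and $|w|\le C$. The identity $\Omega^2\dot u\dot v=1+\gamma(w,w)$ then gives $\dot u\le C$. Integrating along $\Gamma$,
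$$|v(x_k)|\approx\ell_k,\qquad |u(x_k)-u_*|+|\theta(x_k)-\theta_*|\le C\ell_k.\tag{4.1}$$
In particular $\delta_k=O(\ell_k)$, so Proposition 3.2 applies again with $\mu=\nu$. Since $\gamma_{AB}=g^{-1}(\xi_A,\xi_B)$, and using (3.2), we find
$$\gamma_{AB}(x_k)=\gamma_{AB}(P)+O(k^{-\nu}).\tag{4.2}$$

**The contradiction.** Consider the integral curve of $L$ ending at $P$. By (4.1) and the bounds on tangential derivatives, (4.2) also holds at the point of this curve where $v=v(x_k)$. Along the curve set
$$\varrho=(\det\gamma)^{1/4}\exp\Big(-\tfrac12\int_v^0\partial_Ab^A\,dv'\Big).$$
Use the affine parameter $\lambda$ with $d\lambda=\Omega^2dv$ and $\lambda(P)=0$, so that $|\lambda|\approx|v|$. The Raychaudhuri equation is
$$\varrho''=-G\varrho,\qquad G=\tfrac12\Omega^{-4}\big(|\hat\chi|^2+Ric(L,L)\big)\ge0.$$
The exponential factor in $\varrho$ is $1+O(|v|)$. So Lemma 3.3 applies, and its conclusion contradicts (1.4). ∎

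## 5. Strong Cosmic Censorship for two-ended black holes

### 5.1 The global structure of the development

We take $M$ to be the part of the development strictly to the future of the initial hypersurface. Then $M=Q\times\mathbb S^2$ and $g=-\Omega^2du\,dv+r^2d\sigma_{\mathbb S^2}$. With $e$ the charge, (1.1) implies
$$\partial_u\partial_v(r^2)=\tfrac12\Omega^2\big(e^2r^{-2}-1\big),\tag{5.1}$$
$$\partial_u(\Omega^{-2}\partial_ur)=-r\Omega^{-2}(\partial_u\phi)^2,\qquad \partial_v(\Omega^{-2}\partial_vr)=-r\Omega^{-2}(\partial_v\phi)^2,\tag{5.2}$$
$$\partial_u\partial_v(r\phi)=\phi\,\partial_u\partial_vr.\tag{5.3}$$

The next theorem collects everything we use about the evolution. It combines the boundary characterization, the $C^0$-stability theorem and the interior blow-up theorem of [LO1, §§4–5] with the lower bound on the event horizon from [LO2]. These build on [K, D1, D2, DR].

**Theorem 5.1 ([LO1, LO2]).** *For data in $\mathcal G$, the null coordinates can be chosen so that the following hold, together with the statements obtained by exchanging the two ends.*

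*(a) $Q$ is a bounded subset of $\{u<0,v<0\}$. It contains the past of each of its points, down to the initial curve $\Sigma$. Moreover $r_\Sigma:=\inf_\Sigma r>0$.*

*(b) The future boundary of $Q$ consists of the following parts.*

- *On $\{v=0\}$: null infinity $\mathcal I_1^+=\{u<u_{\mathcal H}\}$, where $r\to\infty$ along rays of constant $u$; the point $i_1^+=(u_{\mathcal H},0)$; and a non-empty Cauchy horizon $\mathcal{CH}_1^+=\{u_{\mathcal H}<u\le u_{\mathcal{CH}}\}$.*
- *On $\{u=0\}$: their analogues $\mathcal I_2^+$, $i_2^+$ and $\mathcal{CH}_2^+$.*
- *An achronal set $\mathcal S$ joining the future endpoints of the Cauchy horizons, unless these meet at $(0,0)$.*

*The function $r$ extends continuously to $\mathcal{CH}_1^+\cup\mathcal S\cup\mathcal{CH}_2^+$. It vanishes on $\mathcal S$ and is positive on the interior of each Cauchy horizon.*

*(c) The functions $\log\Omega$ and $\phi$ extend continuously to the interior of $\mathcal{CH}_1^+$.*

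*(d) There is $\alpha>0$ such that, for all $u_0>u_{\mathcal H}$ sufficiently close to $u_{\mathcal H}$,*
$$\int^0|v|\,\big|\log|v|\big|^\alpha\,(\partial_v\phi)^2(u_0,v)\,dv=\infty.\tag{5.4}$$

In [LO1], the blow-up (5.4) is expressed in an Eddington–Finkelstein coordinate $\mathsf v$, with $|v|$ proportional to $e^{-2\kappa_-\mathsf v}$. There it is the divergence of $\int(\partial_{\mathsf v}\phi)^2d\mathsf v$ with the weight $\log_+^\alpha(1/\Omega)\approx\mathsf v^\alpha$. We take the same $\alpha$ for both ends.

We record three consequences.

- By (5.2), once $\partial_ur<0$ on a ray of constant $v$, it stays negative and $\Omega^2/|\partial_ur|$ is non-increasing in $u$. The same holds with $u$ and $v$ exchanged.
- By asymptotic flatness, it follows that $\partial_ur<0$ for $v$ near $0$, and $\partial_vr<0$ for $u$ near $0$. Both derivatives are negative wherever $r<r_\Sigma$.
- By (5.1) and (c), $\partial_ur$ extends continuously to the interior of $\mathcal{CH}_1^+$.

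### 5.2 The area-radius is not constant on a bifurcate Cauchy horizon

Theorem 5.1 gives no control of $\Omega$ at the corner $(0,0)$. The following lemma will make up for this.

**Lemma 5.2.** *If the two Cauchy horizons meet at $(0,0)$, then $r$ is not constant on their union.*

*Proof.* Suppose that $r\equiv r_*>0$ there. Then $\partial_ur=0$ on the interior of $\mathcal{CH}_1^+$. Integrate the first equation of (5.2) over a compact interval of $u$ and let $v\to0$. This gives $\int(\partial_u\phi)^2du\to0$, so $\phi$ is constant on the interior of $\mathcal{CH}_1^+$. Likewise it is constant on the interior of $\mathcal{CH}_2^+$.

Take a small rectangle $R=[u_1,0)\times[v_1,0)$, on which $\partial_ur<0$ and $\partial_vr<0$. Since $\partial_u(r^2)$ is negative and tends to $0$ as $v\to0$, the right side of (5.1) is positive somewhere in $R$. Hence $r_*<|e|$. After shrinking $R$, we have $\partial_u\partial_v(r^2)>0$ throughout. Thus $|\partial_u(r^2)|$ decreases in $v$, and $|\partial_v(r^2)|$ decreases in $u$. With $\Delta=r^2(u_1,v_1)-r_*^2$, we get
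$$\iint_R\partial_u\partial_v(r^2)=\Delta,\qquad \iint_R|\partial_u(r^2)\,\partial_v(r^2)|\le\Delta^2.$$
After shrinking $R$ again, $H=r^{-1}\partial_u\partial_vr$ therefore satisfies $\|H\|_{L^1(R)}\le\frac12$.

For any constant $c$, the function $\psi=r(\phi-c)$ solves $\partial_u\partial_v\psi=H\psi$, by (5.3). Its values on the two past sides of $R$ are continuous up to their endpoints, by (c). Integrating from those sides shows first that $\psi$ is bounded, and then that it is continuous on $\bar R$.

So $\phi$ takes the same constant value on both future sides. Choose $c$ to be this value. Integrating from the future sides gives $\sup|\psi|\le\frac12\sup|\psi|$. Hence $\phi$ is constant on $R$.

By (5.2), $\partial_vr$ is then bounded on $\{u=u_1\}$ as $v\to0$. By (5.1) and (c), it is also bounded on $\{u=u_0\}$. Now (5.2) gives $\int^0(\partial_v\phi)^2(u_0,v)\,dv<\infty$, which contradicts (5.4). ∎

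### 5.3 The endpoint of a regular boundary point

Fix any continuous future extension, a boundary chart, and $\nu>\alpha$. Let $q$ be $\nu$-regular, with $x_k$ and $\Gamma$ as in Section 3.2.

Let $n\in\mathbb S^2\subset\mathbb R^3$ denote the angular position. The rotations about three orthonormal axes satisfy
$$g(K_i,K_j)=r^2(\delta_{ij}-n_in_j).\tag{5.5}$$
Proposition 3.2 gives covectors $a(K)$, linear in $K\in\mathfrak{so}(3)$, such that $g(K,\cdot)(x_k)=a(K)+o(k^{-\nu})$. Taking the trace of (5.5) and using (3.2), we find $r_*\ge0$ with
$$r^2(x_k)=r_*^2+O(k^{-\nu}).\tag{5.6}$$

The curve $\Gamma$ is future-inextendible in $M$, and $u,v$ increase along it. Its projection therefore converges to a point $P=(u_*,v_*)$ of the future boundary of $Q$. We treat the parts of this boundary in turn.

### 5.4 Null and timelike infinity

**Proposition 5.3.** *The point $P$ does not lie on null or timelike infinity.*

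*Proof.* By symmetry, suppose that $v_*=0$ and $u_*\le u_{\mathcal H}$. Each ray of constant $u<u_*$ has $r\to\infty$. By (5.2), $\partial_vr>0$ on the whole ray. In particular $r\ge r_\Sigma$ on $\Gamma$.

*Timelike homotopies stay in the chart.* Consider a continuous family of timelike curves in $M$ with fixed endpoints in $D$ near $q$, one of which lies in $D$. Lying in $D$ is an open condition. It is also closed: curves in $D$ with these endpoints stay in a compact subset of the chart, and the graph of $f$ is disjoint from $M$. So all the curves lie in $D$, and their lengths are bounded by a constant that depends only on the chart. We construct homotopies that violate this bound.

*Making the tail radial.* Write $\Gamma=(c,n)$, parametrized by proper time $\lambda\in[0,\lambda_*)$ and starting near $q$. On each segment, $r^4|\dot n|^2=\sum_ig(K_i,\dot\Gamma)^2$ is constant. It is uniformly bounded by Section 5.3, so $n$ has finite length. Put
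$$\mathsf a(\lambda)=\int_0^\lambda|\dot n|,\qquad \mathsf b(\lambda)=\int_0^\lambda r^{-1}\Omega\sqrt{\dot u\dot v},$$
and write $n=\mathsf n\circ\mathsf a$, with $\mathsf n$ parametrized by arclength. Since $\Gamma$ is timelike, $\dot{\mathsf a}<\dot{\mathsf b}$. We can therefore fix $\lambda_1<\lambda_*$ with $\frac12(\mathsf a+\mathsf b)(\lambda_1)\ge\mathsf a(\lambda_*)$.

For $\lambda_2\in(\lambda_1,\lambda_*)$, interpolate linearly on $[0,\lambda_2]$ between $\mathsf a$ and
$$\min\big\{\tfrac12(\mathsf a+\mathsf b),\ \mathsf a(\lambda_2)\big\}.$$
Every interpolant has the same endpoint values and has derivative in $[0,\dot{\mathsf b})$. Composing with $\mathsf n$, and keeping $c$ fixed, gives a timelike homotopy with fixed endpoints. It deforms $\Gamma|_{[0,\lambda_2]}$ into a curve that is radial on $[\lambda_1,\lambda_2]$.

Radial timelike curves are graphs of increasing functions $u(v)$. By linear interpolation, the radial piece can be deformed further into any radial timelike curve from $c(\lambda_1)$ to $c(\lambda_2)$.

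*Long radial curves.* Choose $u(\lambda_1)<u'<u''<u_*$, and $v_1>v(\lambda_1)$ close to $0$. On $[u',u'']\times[v_1,0)$ we have $\partial_ur<0$. By (5.2), we also have $\Omega^2\ge c_0\,\partial_vr$ there, for some $c_0>0$.

Use $(u,r)$ as coordinates on this strip. For $r'$ large and any $r''>r'$, the strip contains the straight segment from $(u',r')$ to $(u'',r'')$. Along it, $\partial_vr\,\dot v=\dot r-\partial_ur\,\dot u\ge\dot r$. The segment is thus timelike, with length at least
$$\sqrt{c_0\,(u''-u')(r''-r')}.$$
For $\lambda_2$ close enough to $\lambda_*$, it extends to a timelike curve from $c(\lambda_1)$ to $c(\lambda_2)$. Taking $r''$ large gives the contradiction. ∎

### 5.5 The Cauchy horizons

We now know that $P\in\mathcal{CH}_1^+\cup\mathcal S\cup\mathcal{CH}_2^+$, so $r(P)=r_*$.

**Proposition 5.4.** *We have $r_*=0$.*

*Proof.* Suppose that $r_*>0$. By Theorem 5.1(b), Lemma 5.2 and symmetry, we may assume one of the following:

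- $P$ is an interior point of $\mathcal{CH}_1^+$;
- $P=(0,0)\in\mathcal{CH}_1^+$, and $r$ is not constant on $\mathcal{CH}_1^+$.

Take $u_0<u_*$ as in (5.4), and $v_1$ close to $0$. After discarding an initial part of $\Gamma$, we claim that
$$\sup_{v_1\le v<0}\int_{u_0}^{u_*}\Omega^2(u,v)\,du<\infty,\qquad \int_\Gamma\Omega^2\,du<\infty.\tag{5.7}$$
In the first case this follows from (c).

In the second case, choose an interior point $(u_1,0)$ of $\mathcal{CH}_1^+$ where $\partial_ur<0$. Then $\Omega^2\le C|\partial_ur|$ on $\{u_1\}\times[v_1,0)$. By monotonicity this holds on all of $[u_1,0)\times[v_1,0)$. Together with (c), this gives the first bound. Near the corner we also have $\partial_vr<0$, so $|\partial_ur|\,du\le-dr$ along $\Gamma$. This gives the second.

Let $(u_k,v_k)$ be the projection of $x_k$. The part of $\Gamma$ beyond $x_k$ has length at least $c\,\ell_k$. By Cauchy–Schwarz and (5.7), this length is
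$$\int\Omega\sqrt{\dot u\dot v}\le C|v_k|^{1/2}.$$
Hence $|v_k|\ge c\,4^{-k}$.

On $[u_0,u_*)\times[v_1,0)$ the radius is bounded below, so (5.1) gives $|\partial_u\partial_v(r^2)|\le C\Omega^2$. Integrate over $[u_0,u_k]\times[v_k,0)$ and use (5.7):
$$r^2(u_0,v_k)-r^2(u_0,0)\le r^2(u_k,v_k)-r^2(u_k,0)+C|v_k|.$$
Since $r$ is non-increasing along $\mathcal{CH}_1^+$, we have $r(u_k,0)\ge r_*$. By (5.6), the right side is at most $C(k^{-\nu}+|v_k|)$.

Apply Lemma 3.3 to $\varrho=r(u_0,\cdot)$, in the affine parameter $d\lambda=\Omega^2dv$. Here $|\lambda|\approx|v|$ by (c), and $G=\Omega^{-4}(\partial_v\phi)^2$ by (5.2). The conclusion of the lemma contradicts (5.4). ∎

### 5.6 The singularity $\{r=0\}$

**Proposition 5.5.** *The set of $y$ for which $q(y)$ is $\nu$-regular has measure zero.*

*Proof.* Let $q(y)$ be $\nu$-regular, so that $r_*=0$.

*The radius vanishes at least linearly.* By (5.5), every $a(K)$ is null or zero. A subspace consisting of such covectors has dimension at most one. We may therefore choose the axes so that $a(K_1)=a(K_2)=0$. By (5.5) and part 2 of Proposition 3.2,
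$$r^2(x_k)\le\big(g(K_1,K_1)+g(K_2,K_2)\big)(x_k)\le C\ell_k^2.$$

In the coordinates centred at $q$, the points of the vertical axis with $-\ell_{k+1}\le t\le-\ell_{k+2}$ lie in the future of $x_k$ and in the past of $x_{k+3}$. So the projection of the axis also converges to $P$. Once $r<r_\Sigma$, the radius decreases along future causal curves. Returning to the boundary chart, we conclude that
$$r(t,y)\le C(y)\,\big(f(y)-t\big)\quad\text{for }t\text{ close to }f(y).\tag{5.8}$$

*The region of small radius has small volume.* Consider segments $\{u_1\}\times I\subset Q$, with $u_1$ rational and $I$ an open interval with rational endpoints, on which
$$\partial_ur<0\qquad\text{and}\qquad\int_I\frac{\Omega^2}{|\partial_ur|}(u_1,v)\,dv<\infty.$$
To each associate the region $\mathcal V=\{u>u_1,\ v\in I\}\subset M$. Include also the regions obtained by exchanging $u$ and $v$. This is a countable family. By the monotonicity of $\Omega^2/|\partial_ur|$,
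$$\operatorname{Vol}\big(\mathcal V\cap\{r<\rho\}\big)=2\pi\iint r^2\Omega^2\,du\,dv\le\frac{2\pi\rho^3}3\int_I\frac{\Omega^2}{|\partial_ur|}(u_1,v)\,dv.\tag{5.9}$$

*The vertical line below $q(y)$ eventually lies in some $\mathcal V$.* There are three cases.

- If $v_*<0$, the ray $\{v=v_*\}$ ends either at $P$ or at an earlier point, which must lie in $\mathcal S$. In both cases $r\to0$ along the ray. So $\partial_ur(u_1,v_*)<0$ for some rational $u_1<u_*$, and we take a small interval $I\ni v_*$.
- If $u_*<0$, we exchange $u$ and $v$.
- If $P=(0,0)$, then $r$ vanishes at the future endpoint of $\mathcal{CH}_1^+$, by Theorem 5.1(b). So $\partial_ur(u_1,0)<0$ at some interior point with $u_1$ rational. By (c), we can take $I=(v_1,0)$.

*Conclusion.* For $j\in\mathbb N$, let $Y_{\mathcal V,j}$ be the set of $y$ such that
$$(t,y)\in\mathcal V\quad\text{and}\quad r(t,y)\le j\,(f(y)-t)\qquad\text{whenever }0<f(y)-t<1/j.$$
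By (5.8) and the previous step, these countably many sets contain every $y$ for which $q(y)$ is $\nu$-regular.

For $\ell<1/j$, the set $D\cap\mathcal V\cap\{r<j\ell\}$ contains a vertical segment of length $\ell$ over each $y\in Y_{\mathcal V,j}$. In the chart, the volume of $g$ is comparable to Lebesgue measure. By Fubini's theorem and (5.9), the outer measure of $Y_{\mathcal V,j}$ is at most $C_{\mathcal V}\,j^3\ell^2$. Letting $\ell\to0$ shows that it is zero. ∎

**Proof of Theorem 1.4.** Suppose that a future extension in one of the three classes exists, and take a boundary chart. Choose $\nu>\alpha$, with $2\nu+2<N$ in the third case. By (1.2) and Lemma 2.3, the point $q(y)$ is $\nu$-regular for almost every $y$. This contradicts Proposition 5.5. ∎

## 6. Summary and future directions

For generic two-ended spherically symmetric solutions of (1.1), the $C^0$ formulation of Strong Cosmic Censorship fails by a narrow margin. The development extends in $C^0\cap W^{1,1}_{loc}$, but it extends in no Hölder class and in no $C^0\cap W^{1,p}_{loc}$ with $p>1$. In particular it cannot be continued as a weak solution in Christodoulou's sense.

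Three questions remain open.

- **Rotating black holes.** We have not verified the hypotheses of Theorem 1.5 for the spacetimes of [LS]. The main task is to establish (1.4) along every outgoing generator.
- **Local statements.** Theorem 1.5 concerns curves that stay timelike at their endpoint, as in Definition 1.1. It does not cover the wider notion of extension across $\{v=0\}$ used in [CS], which includes their corner extensions.
- **Gravitational collapse.** Sections 2 and 3 do not depend on the matter model, apart from (1.2) in the Sobolev case. Applying them to one-ended charged collapse would require the generic lower bound on the event horizon and control of singularities at the centre.
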